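# Constant-factor anyprice shares for subadditive agents with arbitrary entitlements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that indivisible goods can always be allocated to agents with subadditive valuations and arbitrary entitlements so that every agent receives a constant fraction of her anyprice share (APS). The best previous guarantee was (1−o(1)) log log m / log m for m goods. For equal entitlements our constant is 1/14. This also settles the existence of constant-factor maximin share allocations for subadditive valuations, where the best bound for n agents was Ω(1/log\* n). The main step shows that four copies of each good suffice to give every agent half of her APS. Its proof turns the guiding graph of Seddighin and Seddighin into a stochastic game.

## 1. Introduction

Let M be a set of m goods. Each of n agents has a valuation v_i : 2^M → ℝ_{≥0}. Throughout, valuations are monotone and subadditive, with v_i(∅) = 0. Agent i has an *entitlement* b_i > 0, and Σ_i b_i ≤ 1.

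The *anyprice share* APS_i was introduced by Babaioff, Ezra and Feige [1]. It is the value that agent i can afford with budget b_i under any nonnegative prices summing to 1. We use their equivalent definition: APS_i is the largest t for which some distribution μ_i on bundles satisfies

$$v_i(S)\ge t\ \text{ for all } S\in\operatorname{supp}\mu_i,\qquad \Pr_{S\sim\mu_i}[e\in S]\le b_i\ \text{ for all } e\in M .$$

The *maximin share* MMS_i is the largest t such that M can be partitioned into n bundles, each worth at least t to i. If b_i = 1/n, then APS_i ≥ MMS_i. A *ρ-APS allocation* consists of disjoint bundles A_i with v_i(A_i) ≥ ρ·APS_i for all i. A ρ-MMS allocation is defined in the same way.

### Previous results

**Arbitrary entitlements.** Constant guarantees were known for three subclasses: 3/5 for additive valuations [1], 1/3 for submodular valuations [2], and 1/6 for XOS valuations [6]. For subadditive valuations, the best guarantee was (1−o(1)) log log m / log m, due to Feige and Grinberg [6]. They showed that this is the limit of the bidding game of [1], and left open whether a constant is possible.

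**Equal entitlements.** The MMS guarantee for subadditive valuations has improved as follows.

| Guarantee | Source |
|---|---|
| Ω(1/log m) | Ghodsi et al. [9] |
| Ω(1/(log n log log n)) | Seddighin and Seddighin [12] |
| 1/(14 log n) | Feige and Huang [7] |
| Ω(1/(log log n)²) | Seddighin and Seddighin [13] |
| Ω(1/log log n) | Feige [5] |
| Ω(1/log\* n) | Li and Sun [10] |

Li and Sun (November 2026) state the existence of a constant as an open problem. No guarantee above 1/2 is possible [9].

### New results

**Theorem 1.** Consider any instance with subadditive valuations.

- **(a)** For arbitrary entitlements, a (1/4096)-APS allocation exists.
- **(b)** For equal entitlements, a (1/14)-APS allocation exists. In particular, a (1/14)-MMS allocation exists.
- **(c)** For arbitrary entitlements, some allocation gives every agent i value at least APS_i/8 − (3/4)·max_e v_i({e}).

All three parts rest on the following theorem.

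**Theorem 2 (four copies suffice).** Let x_1, …, x_n > 0 with Σ_i x_i ≤ 1. Let μ_i be distributions on bundles with Pr_{S∼μ_i}[e ∈ S] ≤ x_i for all i and e. Then there are bundles S_i ∈ supp μ_i and subsets A_i ⊆ S_i such that v_i(A_i) ≥ v_i(S_i)/2 for every i, and every good lies in at most four of the A_i.

The factor 1/2 cannot be improved with any number of copies smaller than n, as an example from [6] shows. Take M = [n]^n, and let μ_i be uniform on the n slices that fix coordinate i. Agent i values a set at 2 if it contains one of her slices, and values every other nonempty set at 1. Any choice of one slice per agent has a good common to all n slices.

Our results concern existence. We do not claim a polynomial-time algorithm.

### The idea

The guiding graph of Seddighin and Seddighin [13], which extends Feige's rounding [4], uses two facts.

1. If a bundle appears in k+1 symmetric situations and each of its goods is lost in at most one of them, then at most one situation leaves less than half its value.
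2. The conflicts over any one good form a subcritical branching process, so they can be resolved on a finite tree.

Together these give failure probability 1/(k+1). Agents who fail are served from a new copy of the goods, and so the number of copies grows with n. Letting them retry in the same copy would harm other agents adaptively and destroy the symmetry.

We restore the symmetry by letting agents grow their own parts of the guiding tree adaptively, subject to a branching budget. This defines a symmetric stochastic game. A strategy-stealing argument shows that the bound 1/(k+1) holds against *every* pattern of retries.

An attempt with parameter k has cost proportional to k, so a failure probability of order 1/k just fails to bound the expected cost of retrying. We therefore retry in two copies of the goods. The two failure bounds multiply, and the expected cost converges.

Competing against independent copies of one's opponents is an idea also used in [8] and [3]. A bidding proof of the lemma of [13] appears in [11]. We remove the extra copies with a theorem of Feige [5]. With unequal entitlements, individually valuable goods need a separate argument, given in Section 6.

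## 2. Growing the guiding tree

Sections 2–4 prove Theorem 2. If ∅ ∈ supp μ_i, we take S_i = A_i = ∅ and delete agent i. So assume that all bundles in the supports are nonempty. Put x_min = min_i x_i. Fix θ ∈ (0,1), to be chosen in Section 4.

A **token** is a triple (L, h, β), where ∅ ≠ L ⊆ M, the *height* h is a nonnegative integer, and the *budget* β lies in [0, θ]. A token represents a tree node of depth h, and L consists of the goods common to all bundles on the path to that node.

A **side** is a finite multiset of tokens. For nonempty S, let I_S be the side whose only token is (S, 0, θ). The height of a good e in a side T is

$$H_T(e)=\max\{h : (L,h,\beta)\in T,\ e\in L\},\qquad \max\emptyset=-\infty .$$

A **move** on a side chooses one of its tokens (L, h, β), an agent j, and an integer ℓ ≥ 1 with ℓx_j ≤ β. It has the following random effect.

1. The token's budget drops to β − ℓx_j.
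2. A fresh bundle S′ ∼ μ_j is drawn.
3. If L ∩ S′ ≠ ∅, then ℓ tokens (L ∩ S′, h+1, θ) are added to the side.

A side has finitely many available moves, and each move has finitely many outcomes.

**Lemma 3.** Starting from finitely many sides, every adaptively chosen sequence of moves is finite almost surely.

*Proof.* Let Ψ ≥ 0 be the sum of |L|·β over all tokens. Since E|L ∩ S′| ≤ x_j|L|, the conditional expected change of Ψ in a move is at most

$$-|L|\,\ell x_j+\ell\theta\,x_j|L|\le-(1-\theta)x_{\min}.$$

So the expected number of moves is at most the initial value of Ψ divided by (1−θ)x_min. ∎

## 3. The game

Fix an agent i, a nonempty bundle S and an integer k ≥ 1. A **position** is a tuple T = (T_0, …, T_k) of sides. Agent i will control sides 1, …, k, and side 0 will represent all her competition.

For 0 ≤ j ≤ k, define

$$W_j(T)=\{e\in S : H_{T_j}(e)>H_{T_l}(e)\text{ for all } l\ne j\}.$$

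Let κ_j(T) = 1 if v_i(S ∖ W_j(T)) < v_i(S)/2, and let κ_j(T) = 0 otherwise.

The sets W_j(T) are disjoint, so any two of the sets S ∖ W_j(T) cover S. As in [13], subadditivity gives

$$\sum_{j=0}^k\kappa_j(T)\le 1. \tag{1}$$

For a move a available at T, write P_a f(T) for the expected value of a function f after the move. Moves a and a′ on different sides do not affect each other's availability, and they satisfy P_a P_{a′} = P_{a′} P_a.

**Lemma 4.** There is a function F = F^{i,S,k} from positions to [0,1] with the following properties.

- **(a)** P_a F(T) ≤ F(T) for every move a on side 0.
- **(b)** If κ_0(T) = 1 and F(T) < 1, then some move a on one of the sides 1, …, k satisfies P_a F(T) ≤ F(T).
- **(c)** F(I_S, …, I_S) ≤ 1/(k+1).

*Proof.* For each j, consider the equation

$$F_j(T)=\max\Big\{\max_{a\text{ on side }j}P_aF_j(T),\ \ \min\big\{\kappa_j(T),\ \min_{a\text{ not on side }j}P_aF_j(T)\big\}\Big\}. \tag{2}$$

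Here an empty maximum is 0 and an empty minimum is 1.

The right side is monotone in F_j. At each T it depends continuously on finitely many values of F_j. Iterating it from the zero function therefore gives an increasing sequence whose pointwise limit is a [0,1]-valued solution. Let F_j be this solution, and put F = F_0.

Property (a) is immediate from (2). If κ_0(T) = 1, then (2) gives F(T) ≥ min_a P_a F(T), where a ranges over the moves not on side 0. If also F(T) < 1, this set of moves is nonempty. This proves (b).

For (c) we use the following principle.

*Maximum principle. Let g be a bounded function on a set 𝒫 of positions. Suppose that whenever g(T) > 0, there is a move a, all of whose outcomes lie in 𝒫, with P_a g(T) ≥ g(T). Then g ≤ 0 on 𝒫.*

To see this, start at any T ∈ 𝒫 and play such moves for as long as g > 0. By Lemma 3 the play stops almost surely, and it stops at a position with g ≤ 0. The values of g form a bounded submartingale, so g(T) ≤ 0.

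*Claim 1. If a is a move not on side j, then F_j(T) ≤ P_a F_j(T).*

Let 𝒫 be the set of positions at which a is available, and put g = F_j − P_a F_j. Suppose g(T) > 0. The second term of the outer maximum in (2) is at most P_a F_j(T), which is less than F_j(T). Hence F_j(T) = P_{a′}F_j(T) for some move a′ on side j. The outcomes of a′ lie in 𝒫.

By (2), P_{a′}F_j ≤ F_j wherever a′ is available. Therefore

$$P_{a'}g(T)=F_j(T)-P_aP_{a'}F_j(T)\ \ge\ F_j(T)-P_aF_j(T)=g(T).$$

The maximum principle proves the claim.

*Claim 2. Σ_j F_j(T) ≤ 1 for every position T.*

Put g = Σ_j F_j − 1 and suppose g(T) > 0. By (1), some j has F_j(T) > κ_j(T). By (2), F_j(T) = P_a F_j(T) for some move a on side j. For every l ≠ j, Claim 1 gives F_l(T) ≤ P_a F_l(T). Thus P_a g(T) ≥ g(T), and the maximum principle proves the claim.

The construction of the F_j is symmetric under permutations of the sides. So all k+1 of them take the same value at (I_S, …, I_S). Claim 2 now gives (c). ∎

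## 4. Proof of Theorem 2

### Markets and attempts

There are four **markets**, each with its own copy of M. Every agent has a list of **attempts**. Each attempt has a prescribed market and a prescribed **width**:

| Attempt number | Market | Width |
|---|---|---|
| 1 | 1 | 1 |
| 2 | 2 | 1 |
| 2q+1 (q ≥ 1) | 3 | 2^q − 1 |
| 2q+2 (q ≥ 1) | 4 | 2^q − 1 |

An attempt of agent i with width k has **cost** kx_i.

Choose an integer Q with (2^Q − 1)x_min > 1, and set

$$\gamma=\sum_{q=1}^{Q}(2^q-1)\big(2^{-2q}+2^{-2q-1}\big).$$

The corresponding infinite series sums to (3/2)(1 − 1/3) = 1, so γ < 1. Fix θ with

$$\max\{\gamma,\ 1-x_{\min}\}<\theta<1 .$$

To **open** an attempt α of agent i with width k, draw a fresh bundle S_α ∼ μ_i and create k sides, each equal to I_{S_α}. These are the *own sides* of α.

For any attempt α, opened or not, and any nonempty S, define the **opposing side** O_α(S). It consists of the following tokens.

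- The *root token* (S, 0, θ − c), where c is the total cost of the opened attempts other than α in α's market.
- A token (L ∩ S, h+1, β) for each token (L, h, β) in the own sides of those other attempts, provided L ∩ S ≠ ∅.

The process below always keeps c ≤ θ.

Suppose α is open, with own sides T_1, …, T_k. Its *position* is T^α = (O_α(S_α), T_1, …, T_k), and its **holding** is S_α ∖ W_0(T^α).

**Lemma 5.** The holdings of distinct opened attempts in the same market are disjoint.

*Proof.* For e ∈ S_α, let h_α(e) be the largest height of e in an own side of α. Then α holds e exactly when h_α(e) is at least the height of e in O_α(S_α).

If e also lies in S_{α′}, for another opened attempt α′ in that market, the latter height is at least h_{α′}(e) + 1. So if both attempts held e, we would have h_α(e) > h_{α′}(e) > h_α(e). ∎

### The process

Each agent has at most one *current* attempt. She is **served** if she has a current attempt α whose holding is worth at least v_i(S_α)/2, that is, if κ_0(T^α) = 0. A served agent may later become unserved.

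Initially no attempt is open. While some agent is unserved, take the unserved agent i of least index and perform one of the following steps.

1. **She has no current attempt.** She *requests* the next attempt on her list. If opening it would raise the combined cost of all opened attempts in markets 3 and 4 above θ, the process **aborts**. Otherwise the attempt is opened and becomes current.
2. **Her current attempt α has F(T^α) < 1.** She makes a move on an own side of α, as provided by Lemma 4(b).
3. **Her current attempt α has F(T^α) = 1.** She *abandons* α. It remains in its market as an opened attempt, but its own sides never change again.

Here F = F^{i,S_α,k}, where k is the width of α.

We check that c ≤ θ always holds in the definition of O_α(S). In markets 3 and 4 this follows from the abort rule. In markets 1 and 2 each agent has only one attempt, of width 1. So for an attempt of agent i we have c ≤ Σ_{j≠i} x_j ≤ 1 − x_min < θ.

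Requesting attempt 2Q+1 causes an abort, because its cost exceeds 1. Hence steps 1 and 3 occur a bounded number of times. By Lemma 3, the process terminates almost surely.

If it terminates without aborting, every agent is served. By Lemma 5, the holdings of the current attempts then use each good at most four times, which is the conclusion of Theorem 2. It remains to show that the abort probability is less than 1.

### One supermartingale per attempt

**Lemma 6.** Fix α and a nonempty S. Consider a step that opens another attempt in α's market, or makes a move on an own side of another attempt in that market. This step either leaves O_α(S) unchanged or acts on it as an available move.

*Proof.* Suppose the step opens an attempt of agent j with width ℓ. It lowers the root budget of O_α(S) by ℓx_j, and that budget stays nonnegative. It draws S′ ∼ μ_j and, if S ∩ S′ ≠ ∅, adds ℓ tokens (S ∩ S′, 1, θ). This is a move at the root token.

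Now suppose the step is a move with parameters j and ℓ at a token (L, h, β) of another attempt. If L ∩ S = ∅, then O_α(S) does not change. Otherwise the token (L ∩ S, h+1, β) loses ℓx_j of its budget, and ℓ tokens (L ∩ S ∩ S′, h+2, θ) are added if that intersection is nonempty. This is the move with the same parameters at (L ∩ S, h+1, β). ∎

For an attempt α of agent i with width k, define a process X_α by

$$X_\alpha=\begin{cases}\mathbb E_{S\sim\mu_i}\,F^{i,S,k}\big(O_\alpha(S),I_S,\dots,I_S\big)&\text{before }\alpha\text{ is opened},\\[2pt] F^{i,S_\alpha,k}(T^\alpha)&\text{while }\alpha\text{ is current},\\[2pt] 1&\text{after }\alpha\text{ is abandoned}.\end{cases}$$

We keep X_α constant after termination. Initially O_α(S) = I_S, so X_α starts at a value of at most 1/(k+1), by Lemma 4(c).

The process X_α is a supermartingale. It is constant once α is abandoned, and until then the possible steps are as follows.

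- A step in another market does not change X_α. Neither does an abort or the abandonment of another attempt.
- A step covered by Lemma 6 does not increase X_α in conditional expectation, by Lemma 4(a). If α is not yet open, apply this for each S and average.
- Opening α preserves X_α in conditional expectation, because O_α(S) does not involve α itself.
- A move on an own side of α does not increase X_α in conditional expectation, by the choice of that move.
- Abandoning α does not change X_α, which already equals 1.

Each step takes place in a single market, and this market is determined before the step's random draw. So, for a fixed family of attempts in *distinct* markets, at most one of the processes X_α can change in a step, and the past determines which one. Their product is therefore a nonnegative supermartingale.

The product equals 1 once all attempts in the family have been abandoned. Writing k_α for the width of α, we obtain

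$$\Pr[\text{all attempts in the family are abandoned}]\le\prod_\alpha\frac1{k_\alpha+1}. \tag{3}$$

### The abort probability

If agent i requests attempt r, she has abandoned attempts 1, …, r−1. Among these, take the last one in each market that occurs.

Her s-th attempt within any market has k + 1 = 2^s. So the product in (3) for this family is 2^{−(r−1)}, and

$$\Pr[i\text{ requests attempt }r]\le 2^{-(r-1)} .$$

Let C be the total cost of all attempts requested in markets 3 and 4, including a request that causes an abort. No attempt beyond 2Q+1 is ever requested, so

$$\mathbb E\,C\le\sum_i x_i\sum_{q=1}^{Q}(2^q-1)\big(2^{-2q}+2^{-2q-1}\big)\le\gamma .$$

An abort implies C > θ. By Markov's inequality, its probability is at most γ/θ < 1. This proves Theorem 2. ∎

## 5. Removing the copies

The next lemma is due to Feige [5, Theorem 1]. We include a version of his proof for completeness.

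**Lemma 7 (Feige).** Let d be a power of two. Suppose that every good lies in at most d of the sets A_i, and let δ_i ≥ 0 satisfy v_i({e}) ≤ δ_i for all e ∈ A_i. Then there are disjoint sets A′_i ⊆ A_i with

$$v_i(A_i')+\delta_i\ \ge\ \frac{v_i(A_i)+\delta_i}{d}\qquad\text{for all } i .$$

*Proof.* First let d = 2. Consider the game in which two players alternately pick goods from A_i. Let f and s be the largest v_i-values that the first and the second picker, respectively, can guarantee. The second picker has a strategy that holds the first to value at most f. By subadditivity, s ≥ v_i(A_i) − f.

Now let the agents pick unallocated goods from their own sets, one at a time. If the good just picked also lies in another agent's set, and that agent still has an unallocated good, she picks next. Otherwise any agent with an unallocated good picks next. Other agents thus remove at most one good from A_i before i's first pick, between two of her consecutive picks, or after her last pick.

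Agent i follows an optimal strategy in an imaginary two-player game. Before each of her real picks, she gives the imaginary opponent one good. This is the good just removed from A_i, if there is one and it is still free in the imaginary game. Otherwise it is any good free in the imaginary game. Every good that then remains free in the imaginary game is really unallocated, so she can follow her strategy. Once the imaginary game ends, she picks arbitrarily.

With the second picker's strategy she obtains at least s. With the first picker's strategy, making the opening pick only in her imagination, she obtains at least f − δ_i. The better of the two is at least (v_i(A_i) − δ_i)/2, as required.

For d > 2, replace each good by d/2 copies, each lying in at most two of the sets. The case d = 2 produces sets that use every original good at most d/2 times. Now apply induction. ∎

From here on, discard agents with APS_i = 0 and scale so that APS_i = 1. Fix distributions μ_i as in the definition of APS.

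**Proof of Theorem 1(c).** Apply Theorem 2 with x_i = b_i, and then Lemma 7 with d = 4. ∎

**Proof of Theorem 1(b).** While some remaining agent values a remaining good at 1/14 or more, give it to her and remove both. Suppose this happens r times and some agents remain. There are at most n − r of them.

For a remaining agent i, a bundle drawn from μ_i avoids the removed goods with probability at least 1 − r/n. Conditioned on this event, it contains each good with probability at most 1/(n−r).

Apply Theorem 2 to these conditional distributions. Then apply Lemma 7 with d = 4 and δ_i = 1/14. Every remaining agent receives value at least (1/2 + 1/14)/4 − 1/14 = 1/14. ∎

## 6. Arbitrary entitlements: proof of Theorem 1(a)

The reduction just used fails for unequal entitlements. Many agents with small entitlements, each taking one good, can destroy the share of an agent with a large entitlement. We therefore assign single goods only tentatively, and use prices to limit how many of these assignments are later undone.

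Let ρ = 1/4096. Let G_i = {e : v_i({e}) ≥ ρ} be the set of goods that are *large* for i. Any one of them satisfies her. For a set U of agents, write b(U) = Σ_{i∈U} b_i. The price of a set of goods is the sum of its prices.

### Step 1: a greedy assignment

Process the agents in nonincreasing order of entitlement. Each takes one free good that is large for her, if there is one. Let U_0 be the set of agents who take nothing. Let p(e) be the entitlement of the agent holding e, or 0 if e is free. Define

$$\sigma_i=1-b_i|G_i|,\qquad \lambda_i=b_i|G_i|-p(G_i).$$

Since p(M) + b(U_0) ≤ 1, we have

$$\sigma_i+\lambda_i=1-p(G_i)\ \ge\ p(M\setminus G_i)+b(U_0). \tag{4}$$

If i ∈ U_0, every good of G_i has price at least b_i, so λ_i ≤ 0. By (4), σ_i ≥ b(U_0) > 0.

### Step 2: choosing the agents who will receive bundles

Start with U = U_0. Scan the agents outside U_0 that satisfy σ_i ≥ λ_i, in nonincreasing order of σ_i. Add i to U if σ_i > b(U)/2 for the current set U. An added agent gives up her good.

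From now on, U denotes the final set and R = b(U). If U is empty, everyone holds a large good and we are done. So assume R > 0.

Let p′(e) be the entitlement of the agent now holding e, or 0 if e is free. Then p′ ≤ p and p′(M) ≤ 1 − R. We need three facts.

**(i)** *Every i ∈ U has σ_i > 0 and p(M ∖ G_i) ≤ 2σ_i.*

Every i ∈ U has σ_i > 0 and σ_i ≥ λ_i by construction. Now apply (4).

**(ii)** *There is z ∈ U with Σ_{i∈U∖{z}} b_i/σ_i ≤ 3.*

The agents of U_0 contribute at most 1, since each has σ_i ≥ b(U_0). If no agent was added, any z will do. Otherwise let z be the last agent added. Every other added agent i has σ_i ≥ σ_z > b(U∖{z})/2, so together they contribute at most 2.

**(iii)** *Every j ∉ U has b_j|G_j| − p′(G_j) ≥ R/2.*

If σ_j ≤ R/2, the left side is at least (1 − R/2) − (1 − R) = R/2. If σ_j > R/2, then j would have been added had she been scanned. So she was not scanned, and the left side is at least λ_j > σ_j > R/2.

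### Step 3: cheap disjoint bundles for U

Let i ∈ U and S ∼ μ_i. By the union bound, Pr[S ∩ G_i = ∅] ≥ σ_i. By (i), E p(S ∖ G_i) ≤ 2b_iσ_i, so Markov's inequality gives Pr[p(S ∖ G_i) > 4b_i] ≤ σ_i/2. Hence the event

$$S\cap G_i=\emptyset\quad\text{and}\quad p(S)\le 4b_i$$

has probability at least σ_i/2. Let μ′_i be μ_i conditioned on this event. Under μ′_i, each good appears with probability at most x_i := 2b_i/σ_i. By (ii), Σ_{i∈U∖{z}} x_i ≤ 6.

List the agents of U ∖ {z} and cut the list into groups, closing a group as soon as the sum of its x_i exceeds 1. There are at most five closed groups, followed by a final group of sum at most 1.

Apply Theorem 2, with the distributions μ′_i, to the final group and to each closed group without its last agent. Give z and each of these last agents any bundle from the support of her own μ′_i. Every agent of U now has value at least 1/2, and every good is used at most 6·4 + 5 + 1 = 30 times.

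Lemma 7, with d = 32 and δ_i = ρ, gives disjoint sets A_i for i ∈ U with

$$A_i\cap G_i=\emptyset,\qquad p'(A_i)\le 4b_i,\qquad v_i(A_i)+\rho\ge\frac{1/2+\rho}{32}.$$

Next we lower the prices of these sets. List the goods of A_i and cut the list into blocks, closing a block as soon as its p′-price exceeds b_i/4. At most 15 blocks are closed. Separate the last good from each closed block. This expresses A_i as the union of at most 16 sets of price at most b_i/4 and at most 15 single goods.

Let B_i be the most valuable of those sets. Subadditivity gives 16·v_i(B_i) + 15ρ ≥ v_i(A_i), so

$$v_i(B_i)+\rho\ \ge\ \frac{v_i(A_i)+\rho}{16}\ \ge\ \frac{1/2+\rho}{512}. \tag{5}$$

Put Z = ⋃_{i∈U} B_i. Then p′(Z) ≤ R/4.

### Step 4: the displaced agents

Take the goods of Z away from their holders outside U. Let D be the set of agents outside U who now hold nothing. Initially b(D) = p′(Z).

Repeat the following for as long as possible. If some j ∈ D has a good in G_j ∖ Z that is free, or is held by an agent of strictly smaller entitlement, then j takes it and leaves D. The former holder, if any, joins D. Each repetition strictly decreases b(D), so the procedure ends. At the end, b(D) ≤ R/4.

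For e ∉ Z, let p″(e) be the entitlement of its final holder, or 0 if it is free. Then p″ ≥ p′ on M ∖ Z, and the total increase on M ∖ Z is p′(Z) − b(D).

Let j belong to the final set D. Every good of G_j ∖ Z has p″-price at least b_j. Therefore

$$b_j|G_j\setminus Z|\ \le\ p''(G_j\setminus Z)\ \le\ p'(G_j)+p'(Z)-b(D).$$

Combining this with (iii) gives

$$b_j|G_j\cap Z|\ \ge\ \frac R2-p'(Z)+b(D)\ \ge\ \frac R4+b(D)\ \ge\ 2\,b(D).$$

Order D by nonincreasing entitlement. If j is the r-th agent in this order, then b_j ≤ b(D)/r, and so |G_j ∩ Z| ≥ 2r. We can therefore greedily choose pairwise disjoint two-element sets B_j ⊆ G_j ∩ Z for j ∈ D.

### Step 5: the final allocation

The sets B_i, for i ∈ U ∪ D, lie in Z and use each good at most twice. Apply Lemma 7 to them with d = 2. For i ∈ U, use the valuation v_i and δ_i = ρ. For j ∈ D, use the valuation A ↦ |A| and δ_j = 1.

- Each j ∈ D receives a nonempty subset of B_j, and hence a large good.
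- Each agent outside U ∪ D keeps her large good, which lies outside Z.
- By (5), each i ∈ U receives value at least (1/2 + ρ)/1024 − ρ > 1/2048 − ρ = ρ.

These bundles are disjoint, and every agent receives value at least ρ = 1/4096. ∎
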